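\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bmm}{\mathbf{m}}

\begin{document}
\title[Vacuum spacetimes of super-critical regularity]
{Probabilistic local existence for the Einstein vacuum equations below the scaling regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Quasilinear wave equations in three space dimensions are well posed in $H^s\times H^{s-1}$ for $s>2$, and their scaling exponent is $3/2$. We prove that for Gaussian data a local solution exists almost surely as soon as $s>35/24$, a range which contains super-critical exponents. No smallness and no null condition are required, and the result applies to the Einstein vacuum equations without symmetry. The proof divides the probability space into pieces on which the flow is almost Lipschitz, and then uses concentration of measure and velocity averaging on each piece. Uniqueness is obtained only for $s>3/2$.
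\end{abstract}
\maketitle

\section{Introduction}
In \cite{BT1,BT2,BT3}, Burq and Tzvetkov showed that the cubic wave equation, which is ill posed below its scaling exponent, can be solved there for almost every initial datum. Together with the work of Bourgain \cite{Bo}, this started a large literature on semilinear equations. The underlying question is whether low regularity pathologies are typical or exceptional. It is most pressing for quasilinear equations, where the deterministic theory stops well above scaling. In this article we solve quasilinear wave systems, and in particular the Einstein vacuum equations, with random data of super-critical regularity.

Consider on $\T^3$ the system
\begin{equation}\label{QW}
\begin{gathered}
\partial_t^2u-a^{\mu j}(u)\partial_\mu\partial_ju=q(u)(\partial u,\partial u),\\
(u,\partial_tu)|_{t=0}=(u_0,u_1)\in H^s\times H^{s-1}\equiv\mathcal H^s .
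\end{gathered}
\end{equation}
Here $0\le\mu\le3$, $1\le j\le 3$, $\partial=(\partial_t,\nabla)$, and $u$ takes values in an open subset $O$ of a Euclidean space. The scalar coefficients $a^{\mu j}$ and the bilinear map $q$ are smooth on $O$, and $(a^{ij})_{1\le i,j\le3}$ is symmetric and positive definite. The Einstein vacuum equations in wave coordinates have this form. Since \eqref{QW} is formally invariant under $u\mapsto u(\lambda t,\lambda x)$, the critical exponent is $s=3/2$. The following is known.

\begin{theorem}[Smith--Tataru \cite{ST}, Lindblad \cite{Li}]\label{known}
The problem \eqref{QW} is locally well posed in $\mathcal H^s$ for $s>2$. For some choices of $a$ and $q$ it is ill posed in $\mathcal H^2$.
\end{theorem}

Earlier steps are due to Bahouri--Chemin \cite{BC} and to Tataru \cite{Ta}, who reached $s>13/6$. For the Einstein equations, the range $s>2$ is due to Klainerman--Rodnianski \cite{KR}, and the endpoint $s=2$ is the bounded $L^2$ curvature theorem of Klainerman--Rodnianski--Szeftel \cite{KRS}. The closest probabilistic result is that of Bringmann \cite{Br}, who solved a semilinear wave equation with a quadratic derivative nonlinearity for random data with $s\ge1.984$. We shall use the following random data.

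\begin{definition}
Let $(\omega_n)_{n\in\Z^3}$ be independent standard Gaussian vectors of a fixed dimension. A Gaussian field of order $r$ is a series
\begin{equation}\label{field}
\zeta(x)=\sum_{n\in\Z^3}\langle n\rangle^{-r-3/2}\big(C_n\cos(n\cdot x)+S_n\sin(n\cdot x)\big)\omega_n ,
\end{equation}
where the real matrices $C_n,S_n$ are deterministic and uniformly bounded.
\end{definition}

Almost surely such a field belongs to $C^{r'}$ for every $r'<r$. If $|C_n|+|S_n|\gtrsim 1$ for $n\neq0$, it almost surely does not belong to $H^r$. A field of order $r$ is also a field of any lower order, so the upper bound on $s$ below is no restriction as far as existence is concerned. Our first result is the following.

\begin{theorem}\label{main}
Let $35/24<r<s<5/3$, let $O$ be the whole space, and let $u_0,u_1$ be Gaussian fields of orders $s$ and $s-1$. Then almost surely there are $T>0$ and a solution of \eqref{QW} such that
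\begin{equation}\label{class}
(u,\partial_tu)\in C([0,T];\mathcal H^r),\qquad \partial u\in L^2([0,T];L^\infty).
\end{equation}
More precisely, let $u^J$ be the smooth solution with data $P_{\le J}(u_0,u_1)$. For every $\delta>0$ there are $T,C>0$ such that for each $J$, with probability at least $1-\delta$, the solution $u^J$ exists on $[0,T]$ and its norms in \eqref{class} are at most $C$. The solution $u$ is the limit of a subsequence of $(u^J)$.

If $s>3/2$, then $u$ is unique in the space $X$ of Section~\ref{s.class}, with $\sigma>3/2$.
\end{theorem}

In \eqref{QW}, the product $a(u)\partial_\mu\partial_ju$ means $\partial_j(a(u)\partial_\mu u)-\partial_j(a(u))\partial_\mu u$.

Data for the Einstein equations must satisfy the constraints, so we randomize the free data of the conformal method. Let $\Sigma$ be a nontrivial Gaussian field of order $s-1$ with values in the symmetric $3\times3$ matrices, which is trace free and divergence free. Fix a constant $H\ne0$. Let $\phi$ be the positive solution of the Lichnerowicz equation, and define the metric $h$ and the second fundamental form $k$ by
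\begin{equation}\label{lich}
-8\Delta\phi+\tfrac23H^2\phi^5=|\Sigma|^2\phi^{-7},\qquad h=\phi^4dx^2,\qquad k=\phi^{-2}\Sigma+\tfrac H3h .
\end{equation}
Then $(h,k)$ solves the vacuum constraints (see \cite{Is}).

\begin{theorem}\label{einstein}
Let $35/24<r<s<5/3$. Almost surely there are $T>0$ and a Lorentzian metric $g$ on $[0,T]\times\T^3$, with components in the class \eqref{class}, which induces $(h,k)$ on $\{t=0\}$ and satisfies ${\rm Ric}(g)=0$ in the sense of distributions. The smooth vacuum metrics in wave coordinates generated by $P_{\le J}\Sigma$ satisfy, for large $J$, the uniform bounds of Theorem~\ref{main}, and $g$ is the limit of a subsequence of them.
\end{theorem}

If $s\le3/2$ and the coefficients of $\Sigma$ are bounded below, then $k\notin H^{1/2}$. The components ${\rm curl}\,k$ of the spacetime curvature then fail to be in $L^2$, or even in the scale invariant space $H^{-1/2}$. Two limitations should be stressed. For $s\le3/2$ we do not prove uniqueness, or convergence of the whole sequence $(u^J)$. Also, the exponent $35/24$ is surely not optimal; the natural guess is $s>1$.

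Let us explain what changes at $s=3/2$. A random wave of frequency $N$ has amplitude $N^{-s}$. A low frequency change of the metric shifts its phase. Conversely, through the term $q$, a change of the wave acts on the low frequencies; in general relativity this is the back-reaction studied by Burnett \cite{Bu}. In $\mathcal H^{1/2}$ each of these two couplings has norm $N^{3/2-s}$, and their product is the same in every Sobolev space. Thus below scaling the energy method does not control the difference of two solutions, and the usual iterations are not available.

This feedback, however, passes through a small number of low modes. We record these modes in a finite code, and fix both the code and the data at frequencies below $M^{1-\e}$. On the resulting piece of the probability space, the solution is an almost Lipschitz function of the remaining Gaussian variables. By concentration of measure, its frequency $M$ part differs from its mean by a function as small in $L^\infty$ as a random wave, up to a smoother error. The mean solves a wave equation driven by a covariance. Its obvious regularity is $2s-1$, velocity averaging adds $1/4$, and Tataru's Strichartz estimate requires $13/6$. This gives the condition $2s-3/4>13/6$, that is, $s>35/24$.

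Several of these ideas have ancestors. Conditioning on the low frequencies of the data comes from \cite{Br} and from Deng--Nahmod--Yue \cite{DNY}. The code is related to the determining modes of Foias--Prodi \cite{FP} and to the low complexity decompositions of measures in \cite{CD,Au}. The gain of $1/4$ is that of the averaging lemma of DiPerna--Lions \cite{DL}. Difference estimates in $\mathcal H^{1/2}$ appear in \cite{AIT}.

Section~\ref{s.class} sets up the function spaces and states the main uniform bound. Section~\ref{s.diff} compares two solutions with the same code, and Section~\ref{s.set} constructs the pieces. The covariance is estimated in Section~\ref{s.cov}. Theorems~\ref{main} and~\ref{einstein} are proved in Sections~\ref{s.mean} and~\ref{s.ein}. An appendix contains the facts on Gaussian measures.

\smallskip
\noindent{\bf Notation.} The letters $J,K,M,N$ denote dyadic integers. We write $u_N=P_Nu$ for the smooth Littlewood--Paley projections in $x$, with $P_1$ containing the zero mode. Bold letters stand for the pairs $\bu_N=(Nu_N,\partial_tu_N)$. A function has \emph{frequency $N$} if its spectrum lies in $\{\langle n\rangle\sim N\}$. We write $L^pL^q$ for $L^p_tL^q_x$, and $\gamma$ for the standard Gaussian measure in any finite dimension.

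\section{The class of solutions}\label{s.class}
Fix $s\in(35/24,5/3)$ and $0<\e<10^{-3}$ such that
$$
\sigma\equiv s-20\e>35/24,\qquad\text{and set}\qquad \rho\equiv 13/6+2\e .
$$
If $u$ solves \eqref{QW}, then by the chain rule $(u,a(u))$ solves a system of the same type, whose principal coefficients are components of the unknown. We therefore assume from now on that \emph{$a$ is linear}. We write $\Box_u=\partial_t^2-a^{\mu j}(u)\partial_\mu\partial_j$.

On an interval $[0,t_0]\subset[0,1]$, define
\begin{gather*}
|v|_N=\inf_{v=Z+R}\Big(N^{\sigma-1}\|Z\|_{L^\infty L^\infty}+N^{\rho-1}\|R\|_{L^\infty L^2}+N^{\e}\|R\|_{L^2L^\infty}\Big),\\
\|v\|_Y=\sup_N|v_N|_N,\qquad \|u\|_X=\sup_N|\bu_N|_N .
\end{gather*}
Thus $Z$ has the size of a random wave, and $R$ that of a deterministic solution in $\mathcal H^\rho$. If $v$ has frequency $N$, we may assume the same of $Z$ and $R$, at the cost of a constant. Clearly $\|\partial u\|_Y\lesssim\|u\|_X$.

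The two theorems will follow from one statement about smooth solutions.

\begin{definition}\label{adm}
Fix $A\geq1$, a compact set $O_0\subset O$ and a smooth matrix function $G$ on $O$. Let $\zeta$ be a Gaussian field of order $s-1$ with finitely many terms and $|C_n|+|S_n|\le A$. Let $\Omega_0$ be a Borel set of values of $\omega=(\omega_n)$. A family of data depending continuously on $\omega\in\Omega_0$ and bounded in $C^\infty$ is admissible if:
\begin{enumerate}
\item[(A1)] $u(0)$ takes values in $O_0$, and $\|\zeta\|_{C^{s-1-\e}}+\|u(0)\|_{C^{s-\e}}+\|\partial_tu(0)\|_{C^{s-1-\e}}\le A$;
\item[(A2)] $\|\partial u(0)-G(u(0))\zeta\|_{C^{s-\e}}\le A$;
\item[(A3)] for any two points $\omega,\omega'\in\Omega_0$, the difference $w=u-u'$ satisfies
$$
\|\bw_N(0)\|_{L^2}\le A\big(N^{1/2}\|\zeta-\zeta'\|_{H^{-1/2}}+\|\zeta-\zeta'\|_{H^{-11/24}}\big).
$$
\end{enumerate}
\end{definition}

\begin{proposition}\label{uniform}
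For every $\delta>0$ there are $T,B>0$ with the following property. For every admissible family, and for all $\omega\in\Omega_0$ outside a set of measure at most $\delta$, the solution is smooth on $[0,T]$ and $\|u\|_X\le B$. The constants depend neither on the number of terms of $\zeta$ nor on the bounds in $C^\infty$.
\end{proposition}

By (A1), we have $N^{\sigma-1}\|\bu_N(0)\|_{L^\infty}\le C_0A$. We set $B=C_0A+2$. A smooth solution satisfying (A1) is called \emph{controlled} on $[0,t_0]$ if $t_0\le T$ and $\|u\|_X\le B$ on this interval. Implicit constants may depend on the equation and on $s,\e,A,O_0,G$. They do not depend on the small time $T$, or on the large frequency $M_0$ introduced below.

\begin{lemma}\label{basic}
If $\|u\|_X\le B$, then
\begin{equation}\label{b1}
\sum_N\|\bu_N\|_{L^2L^\infty}+\|\partial u\|_{L^\infty L^9}\lesssim1,\quad
\|\bu_N\|_{L^\infty L^3}\lesssim N^{1-\sigma},\quad \|\bu_N\|_{L^\infty L^\infty}\lesssim N^{1/3}.
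\end{equation}
If moreover $u$ takes values in a fixed compact subset of $O$, and $f$ is smooth on $O$, then
\begin{equation}\label{b2}
\|f(u)_{>N}\|_{L^\infty L^3}\lesssim N^{-\sigma},\quad \|f(u)_{>N}\|_{L^\infty L^\infty}\lesssim N^{-2/3},\quad \|f(u)v\|_Y\lesssim\|v\|_Y .
\end{equation}
For $T$ small, controlled solutions stay in a fixed compact subset of $O$, and satisfy
\begin{equation}\label{b3}
\|\partial_t\bu_N\|_{L^\infty L^2}\lesssim N .
\end{equation}
\end{lemma}
\begin{proof}
Bernstein's inequality gives \eqref{b1}. In particular $u(t)$ is bounded in $B^\sigma_{3,\infty}\cap C^{2/3}$. So is $f(u(t))$, which gives the first two bounds in \eqref{b2}. For the third, split $f(u)$ at frequency $N/16$ in $P_N(f(u)v)$. The low part is bounded and meets only the frequencies $\sim N$ of $v$. The contribution of the high part goes into $R$, by the first two bounds and the embedding $Y\subset L^\infty L^6\cap L^2L^\infty$. Finally $\|u(t)-u(0)\|_{L^\infty}\lesssim T^{1/2}$, and \eqref{b3} follows from the equation written in divergence form.
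\end{proof}

We next recall the Strichartz estimate of Tataru \cite{Ta}. Let $\Box=\partial_t^2-c^{\mu j}(t,x)\partial_\mu\partial_j$, where $c$ is bounded, $(c^{ij})$ is uniformly positive and $\|\partial c\|_{L^1L^\infty}\lesssim1$. Then the Strichartz estimates with time exponent $p$ hold on $[0,t_0]$ with a loss of $1/(3p)$ derivatives. A partition of unity transfers them to $\T^3$. Combined with Bernstein's inequality, they give, for some $p=p(\e)>2$,
\begin{equation}\label{tataru}
\|\partial v\|_{L^\infty L^2}+N^{-7/6-\e}\|P_N\partial v\|_{L^pL^\infty}\lesssim\|\partial v(0)\|_{L^2}+\|\Box v\|_{L^1L^2}.
\end{equation}
We set $\|v\|_{S_N}=\|\partial v\|_{L^\infty L^2}+N^{-7/6-\e}\|\partial v\|_{L^2L^\infty}$.

\begin{lemma}\label{strich}
If $\Box v=F_1+F_2$, where $v$ and $F_2$ have frequency $N$, then
$$
\|v\|_{S_N}\lesssim\|\partial v(0)\|_{L^2}+\|F_1\|_{L^1L^2}+N^{7/6+\e}\|F_2\|_{L^2L^1}.
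$$
\end{lemma}
\begin{proof}
By \eqref{tataru}, it suffices to study the solution $w$ of $\Box w=F_2$ with zero data. Fix $t_1$, and let $y$ solve $\Box y=0$ with the same data as $w$ at time $t_1$. We have
$$
\Big|\frac d{dt}\int(\partial_ty\,\partial_tw+c^{ij}\partial_iy\,\partial_jw)\,dx-\int F_2\,\partial_ty\,dx\Big|\lesssim\|\partial c\|_{L^\infty}\|\partial y\|_{L^2}\|\partial w\|_{L^2}.
$$
Integrate over $[0,t_1]$, apply \eqref{tataru} to $y$, and divide by $\|\partial w(t_1)\|_{L^2}$. Gronwall's lemma then gives $\|\partial w\|_{L^\infty L^2}\lesssim N^{7/6+\e}\|F_2\|_{L^{p'}L^1}$. Using \eqref{tataru} once more, we get the required $L^pL^\infty$ bound at frequency $N$ for the Duhamel integral taken over the whole of $[0,t_0]$. Since $p>p'$, the Christ--Kiselev lemma \cite{CK} gives the same bound for the retarded integral.
\end{proof}

\section{Bounds on the difference of two solutions}\label{s.diff}
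For $M$ large, we set
$$
\Lambda=M^{3/32},\qquad N_*=\Lambda^{24}=M^{9/4}.
$$

\begin{proposition}\label{diff}
Let $u,u'$ be controlled on $[0,t_0]$, and let $w=u-u'$. Suppose that
\begin{equation}\label{samecode}
\|\bw_N(t)\|_{L^2}\le M^{-10}\qquad\text{for } N\le\Lambda^2,\quad t\in\Lambda^{-3}\Z\cap[0,t_0].
\end{equation}
Set $d_0=N_*^{1/2-\sigma}+\sup_{N>\Lambda^2}N^{-1/2}\|\bw_N(0)\|_{L^2}$. Then for $N\le N_*$ and $0\le j\le2$,
\begin{equation}\label{diffbound}
\|\bw_N\|_{L^\infty L^2}\lesssim N^{1/2}d_0,\qquad \|\Box_u(N^{-j}\nabla^jw_N)\|_{L^\infty L^2}\lesssim(N^{5/6}+\Lambda)d_0 .
\end{equation}
\end{proposition}
\begin{proof}
Define
$$
d=N_*^{1/2-\sigma}+\Lambda\sup_{N\le\Lambda^2}N^{-1/2}\|\bw_N\|_{L^\infty L^2}+\sup_{\Lambda^2<N\le N_*}N^{-1/2}\|w_N\|_{S_N}.
$$
Let $\theta_K=\Lambda^{-1}$ for $K\le\Lambda^2$, and $\theta_K=\min(1,N_*/K)^{\sigma-1/2}$ otherwise. Using Bernstein's inequality for $K\le\Lambda^2$ and \eqref{b1} for $K>N_*$, we get for all $K$
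\begin{equation}\label{wK}
\|\bw_K\|_{L^\infty L^2}\lesssim K^{1/2}\theta_Kd,\qquad\|\bw_K\|_{L^2L^\infty}\lesssim K^{5/3+\e}d .
\end{equation}

We have $\Box_uw=a(w)\partial\nabla u'+b\,\partial w+b_0w$, where $\|b\|_Y\lesssim1$ by \eqref{b2}, and $|b_0|\lesssim|\partial u'|^2$. With $a=a(u)$, we also have
\begin{equation}\label{para}
\Box_uw_N=P_N\Box_uw+P_N(a_{>N/16}\partial\nabla w)+[P_N,a_{\le N/16}]\partial\nabla w-a_{>N/16}\partial\nabla w_N .
\end{equation}
At each time, the last two terms are $O(\min(\|\partial u\|_{L^\infty},N^{1/3})N^{1/2}d)$ in $L^2$. Moreover
$$
\|P_N(b_0w)\|_{L^2}\lesssim N^{1/2}\|\partial u'\|_{L^9}^2\|w\|_{L^{9/4}}\lesssim N^{1/2}d.
$$
Up to bounded factors and smooth multipliers of order zero, the remaining terms are sums of
$$
\max(1,K_1/K)\,P_N(v_{K_1}\bw_K),\qquad v_{K_1}=Z+R,\qquad|v_{K_1}|_{K_1}\lesssim1 .
$$
Let $N\le N_*$. We distinguish three cases.

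(i) $K_1\lesssim K\sim N$. As in \eqref{b1}, the sum is $O(N^{1/2}d)$ in $L^2L^2$ and $O(N^{5/6}d)$ in $L^\infty L^2$.

(ii) $K\ll K_1\sim N$. Since $N^{3/2-\sigma}\le N_*^{1/24}=\Lambda$, the contribution of $Z$ is bounded in $L^\infty L^2$ by
$$
N^{2-\sigma}\sum_KK^{-1/2}\theta_Kd\lesssim N^{2-\sigma}\Lambda^{-1}d\le N^{1/2}d .
$$
By the second bound in \eqref{wK}, the contribution of $R$ is $O(N^{2-\rho}N^{2/3+\e}d)=O(N^{1/2}d)$ in $L^2L^2$. By the first bound and Bernstein's inequality, it is $O(N^{5/6}d)$ in $L^\infty L^2$.

(iii) $K_1\sim K\gg N$. The contribution of $Z$ is bounded in $L^\infty L^2$ by $\sum_KK^{3/2-\sigma}\theta_Kd\lesssim\Lambda d$. That of $R$ is $O(N^{3/2-\rho}d)$ in $L^\infty L^1$, and hence $O(N^{5/6}d)$ in $L^\infty L^2$.

The same estimates hold with $N^{-j}\nabla^jP_N$ in place of $P_N$. This proves \eqref{diffbound} with $d$ instead of $d_0$, and it remains to show that $d\lesssim d_0$.

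If $\Lambda^2<N\le N_*$, then $\Lambda\le N^{1/2}$. We apply Lemma~\ref{strich}, taking for $F_2$ the last term of case (iii), and get
$$
N^{-1/2}\|w_N\|_{S_N}\lesssim d_0+T^{1/2}d.
$$
If $N\le\Lambda^2$, then
$$
\|\partial_t\bw_N\|_{L^2}\lesssim N\|\bw_N\|_{L^2}+\|\Box_uw_N\|_{L^2}\lesssim N^{1/2}\Lambda d .
$$
Integrating from the previous point of $\Lambda^{-3}\Z$ and using \eqref{samecode}, we get
$$
\Lambda N^{-1/2}\|\bw_N\|_{L^\infty L^2}\lesssim\Lambda M^{-10}+\Lambda^{-1}d\le d_0+\Lambda^{-1}d.
$$
Hence $d\lesssim d_0+(T^{1/2}+\Lambda^{-1})d$, and the last term is absorbed for $T$ small and $M$ large.
\end{proof}

\begin{remark}\label{unique}
If $\sigma>3/2$, then the contributions of $Z$ in (ii) and (iii) are $O(N^{1/2}d)$ without the weights $\theta_K$. We may then take $\Lambda=1$ and $N_*=\infty$, drop \eqref{samecode}, and integrate the bound for $N=1$ from $t=0$. The argument uses only the finiteness of the $X$ norms. It shows that two solutions in $X$ with the same data coincide for a short time, and hence, by iteration, on their common interval.
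\end{remark}

\section{Construction of a set of good data}\label{s.set}
Fix an admissible family. For $\omega\in\Omega_0$, let $T_*(\omega)\le T$ be the supremum of the times $t_0$ such that the solution is controlled on $[0,t_0]$. Since $\partial u\in L^2L^\infty$, the classical energy estimates show that the solution extends smoothly beyond $T_*$. They also show that its higher Sobolev norms on $[0,T_*]$ are bounded uniformly on $\Omega_0$. In particular $T_*$ is upper semicontinuous. For a smooth function, the $X$ norm on $[0,t_0]$ is continuous in $t_0$. Therefore
\begin{equation}\label{stop}
T_*<T\quad\Longrightarrow\quad\|u\|_X=B\ \text{ on }[0,T_*].
\end{equation}

Let $M_0$ be large. For $M\ge M_0$, we set
$$
L=M^{1-\e},\qquad\ell=M^{7/8},\qquad\alpha=M^{-1-\sigma-16\e}.
$$
Since $\sigma>35/24$, we have
\begin{equation}\label{num}
N_*^{1/2-\sigma}\le\alpha\ell^{1/2}\le M^{-2-1/48}.
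\end{equation}
Write $\omega=(\omega^-,\omega^+)$, where $\omega^-$ consists of the $\omega_n$ with $|n|\le L$. Let $t_M$ be the largest multiple of $M^{-10}$ not exceeding $T_*$. The \emph{code} of $\omega$ at level $M$ consists of
\begin{itemize}
\item the number $t_M$;
\item the Fourier coefficients of $(u,\partial_tu)(t)$ for $|n|\le2\Lambda^2$ and $t\in\Lambda^{-3}\Z\cap[0,t_M]$, rounded to precision $M^{-20}$;
\item the code at level $M/2$, if $M>M_0$.
\end{itemize}
The code takes at most $\exp(C\Lambda^9\log M)\le e^\ell$ values, because $\Lambda^9=M^{27/32}$.

An \emph{$M$-cell} of a Borel set $\Omega'\subset\Omega_0$ is a nonempty subset of $\Omega'$ obtained by fixing $\omega^-$ and the code. Its \emph{mass} is its Gaussian measure in the variables $\omega^+$, with the convention that the mass is $1$ if there are no such variables. The partition into cells becomes finer as $M$ increases.

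Two points $\omega,\omega'$ of an $M$-cell satisfy \eqref{samecode} on $[0,t_M]$. Moreover $\zeta-\zeta'$ has spectrum in $\{|n|>L\}$. By \eqref{field} and (A1), for $r\ge0$,
$$
\|\zeta-\zeta'\|_{H^{-r}}\lesssim L^{-r-1/2-s+\e}\min(|\omega-\omega'|,L^{3/2}).
$$
We insert this in (A3). Using $\Lambda^{-1}\le L^{-1/24}$, $L^{-1-s+\e}\le\alpha$ and \eqref{num}, we find that
\begin{equation}\label{d0}
d_0\lesssim\alpha\big(\min(|\omega-\omega'|,M^{3/2})+\ell^{1/2}\big).
\end{equation}

Let $\mathcal B_K$ be the closed convex set of the functions $z+e$ on $\T^3$ such that
\begin{equation}\label{BK}
\|z\|_{L^\infty}\le K^2\alpha\log M,\qquad\|e\|_{L^2}\le K^{1/2}\alpha\ell^{1/2}.
\end{equation}
As before, if $z+e$ has frequency $K$, we may assume the same of $z$ and $e$ at the cost of a constant.

\begin{proposition}\label{good}
There is a Borel set $\Omega_1\subset\Omega_0$ with $\gamma(\Omega_0\setminus\Omega_1)\le2\sum_{M\ge M_0}e^{-M^{7/8}}$ such that for every $M\ge M_0$ and every $M$-cell of $\Omega_1$:
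\begin{enumerate}
\item the mass of the cell is at least $e^{-2\ell}$;
\item any two of its points satisfy $\bu_K(t)-\bu_K'(t)\in C\mathcal B_K$ for all $K\le32M$ and $t\in[0,t_M]$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider an $M$-cell of $\Omega_0$. By \eqref{diffbound} and \eqref{d0}, Lemma~\ref{gauss}(i) applies to the map $\omega^+\mapsto\bu_K(t)$, with $\beta\sim K^{1/2}\alpha$. We apply it for all $K\le32M$ and $t\in M^{-10}\Z\cap[0,t_M]$, and use \eqref{b3} for the other times. We obtain a subset of mass at most $M^{11}e^{-4\ell}\le e^{-3\ell}$ outside which any two points of the cell satisfy (2), with some constant $C_1$.

Say that two points of the cell are \emph{close} if they satisfy (2) with the constant $C_1$. Say that a point is \emph{typical} if its cell has mass at least $e^{-2\ell}$, and the points close to it carry more than half of this mass. This is a Borel condition, by Fubini's theorem. In each cell, the points which are not typical have mass at most $e^{-2\ell}$. Summing over the codes and integrating in $\omega^-$, we see that they have total measure at most $e^{-\ell}$. Two typical points of a cell are close to a common third point, so they satisfy (2) with $C=2C_1$. Let $\Omega^0$ be the set of points which are typical at all levels.

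Define $\Omega^{i+1}$ by removing from $\Omega^i$, for every $M$, all its $M$-cells of mass less than $e^{-2\ell}$. Let $\Omega_1=\bigcap_i\Omega^i$. For a given level, code and value of $\omega^-$, a removal occurs at most once, since nothing is left afterwards. The total measure removed is therefore at most $\sum_Me^\ell e^{-2\ell}$. Finally, a cell of $\Omega_1$ is a decreasing intersection of cells of mass at least $e^{-2\ell}$, which gives (1).
\end{proof}

We denote by $\E_M$ the average over an $M$-cell of $\Omega_1$, for the normalized Gaussian measure. By Fubini's theorem, $\E_M\E_{M'}=\E_M$ for $M'\ge M$. Note also that $t_{M'}\ge t_M$. On $[0,t_M]$, we define the \emph{mean} $m=\E_Mu$. By convexity, $\|m\|_X\le B$, and at every point of the cell
\begin{equation}\label{fluct}
\bu_K(t)-\bmm_K(t)\in C\mathcal B_K,\qquad K\le32M .
\end{equation}
Summing \eqref{fluct} over $K\le M$, and using \eqref{b1} for $K>M$, we obtain
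\begin{equation}\label{close}
\|u-m\|_{L^\infty L^\infty}\lesssim M^{-2/3},\qquad\|u-m\|_{L^\infty L^2}\lesssim M^{-\sigma}.
\end{equation}
In particular, $m$ takes values in a fixed compact subset of $O$.

\section{Bounds on the covariance}\label{s.cov}
Let $K\le K'$. Let $f(u)$ be a component of $K^{1-j}\nabla^ju_K$ or of $K^{-j}\nabla^j\partial_tu_K$, where $0\le j\le2$. Let $f'(u)$ be a quantity of the same kind at frequency $K'$. We set
\begin{equation}\label{Pi}
\Pi(u)=\frac{K'}Kf(u)f'(u).
\end{equation}
Every dyadic piece of $a(u)\partial\nabla u$ or of $\partial u\otimes\partial u$ is a combination of such products, with bounded coefficients.

\begin{proposition}\label{cov}
Let $K\le K'\le32M$ and $N\le32M$. For every $M$-cell of $\Omega_1$, we have on $[0,t_M]$
$$
\|P_N(\E_M\Pi(u)-\Pi(m))\|_{L^1L^2}\lesssim M^{-2/3-10\e}N^{-1/2}.
$$
\end{proposition}
\begin{proof}
Write $\E=\E_M$ and $\tau=M^{-1/2}$. The quantity to be estimated is $P_N\Gamma$, where
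$$
\Gamma=\frac{K'}K\E\big[f(u-m)f'(u)\big]=\frac{K'}K\E\big[f(u-m)f'(u-m)\big].
$$

\emph{Step 1. A direct bound.} Write $f(u-m)=z+e$ by \eqref{fluct}, and $f'(u)=Z+R$. We estimate separately $zf'(u)$, $eZ$ and $eR$, using Bernstein's inequality for $e$ in the last product. By \eqref{num},
\begin{align*}
\|\Gamma\|_{L^\infty L^2}&\lesssim K\alpha(\log M)K'^{\,2-\sigma}+\alpha\ell^{1/2}K'^{\,2-\sigma}+K\alpha\ell^{1/2}K'^{\,2-\rho}\\
&\lesssim\frac KMM^{-11/12-15\e}+M^{-7/6-1/48}.
\end{align*}
This is enough if $K\le M^{3/4}$ or $N\lesssim\tau^{-1}$. From now on, $K>M^{3/4}$ and $N\gg\tau^{-1}$.

\emph{Step 2. Freezing the coefficients.} Divide $[0,t_M]$ into $O(\tau^{-1})$ intervals $I$ of length at most $\tau$, with left endpoints $t_I$. Set
$$
\lambda_I^2=1+\tau^{-1}\int_I\|\partial m\|_{L^\infty}^2dt,\qquad\text{so that}\qquad\sum_I\tau\lambda_I^2\lesssim1 .
$$
Choose a grid of points $x_Q$ of mesh $\sim\tau$, and trigonometric polynomials $\chi_Q\geq0$ of degree $O(\tau^{-1})$, such that
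$$
\sum_Q\chi_Q^3=1,\qquad|\nabla^i\chi_Q|\lesssim\tau^{-i}(1+|x-x_Q|/\tau)^{-10}\quad(0\le i\le2).
$$
To construct them, rescale and periodize a nonnegative Schwartz function with compact spectrum, and translate it along a sufficiently fine grid.

Fix $I$, and let $\Box_Q$ be the operator with the constant coefficients $a(m(t_I,x_Q))$. Its characteristic roots are $\psi_\pm(\xi)=l_Q\cdot\xi\pm|\xi|_Q$, where $|\cdot|_Q$ is a Euclidean norm comparable to the usual one. The function $v_Q(u)=\chi_QK^{-j}\nabla^ju_K$ has frequency $K$, and $\chi_Qf(u)$ is a component of $Kv_Q$ or of $\partial_tv_Q$. Let $\nu$ be the measure $\delta_{t_I}+\tau^{-1}dt$ on $I$. Duhamel's formula gives
\begin{equation}\label{rep}
\chi_Qf(u)(t)=\sum_\pm\int_{[t_I,t]}e^{i(t-t_1)\psi_\pm(D)}\Phi_{Q,\pm}(t_1)\,d\nu(t_1),\qquad t\in I.
\end{equation}
Here $\Phi=\Phi(u)$ is given by a linear map which depends only on the cell. It takes values in the subspace of the Hilbert space $\ell^2_{Q,\pm}L^2(\nu;L^2)$ formed by the functions of frequency $K$, and
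$$
\|\Phi(u)\|^2\lesssim\sum_Q\Big(\|\partial v_Q(t_I)\|_{L^2}^2+\tau\|\Box_Qv_Q\|_{L^2(I\times\T^3)}^2\Big).
$$

Now let $w=u-u'$ be the difference of two solutions in the cell. By \eqref{close}, for $t\in I$,
$$
|a(u(t,x))-a(m(t_I,x_Q))|\lesssim\tau\lambda_I+\|\partial m(t)\|_{L^\infty}|x-x_Q| .
$$
We commute $\Box_Q$ with $\chi_Q$, replace $\Box_Q$ by $\Box_u$, and use \eqref{diffbound}. This gives
$$
\Big(\sum_Q\|\Box_Qv_Q(w)\|_{L^2(I\times\T^3)}^2\Big)^{1/2}\lesssim\tau^{1/2}\big(\tau^{-1}K^{1/2}+\tau\lambda_IK^{3/2}+K^{5/6}+\Lambda\big)d_0 .
$$
Since $K\lesssim\tau^{-2}$, we conclude that $\|\Phi(w)\|\lesssim\lambda_IK^{1/2}d_0$.

The same construction for $f'$ gives a map $\Phi'$. By \eqref{d0}, at every point of the cell,
\begin{equation}\label{high}
\|\Phi'(u-m)\|\lesssim\lambda_IM^2\alpha .
\end{equation}
By \eqref{d0} and Proposition~\ref{good}(1), Lemma~\ref{gauss}(ii) applies to $\Phi$, with $\beta\sim\lambda_IK^{1/2}\alpha$. It gives $\Phi(u-m)=\Phi^\flat+\Phi^\sharp$ on an enlarged probability space. Let $f_Q^\flat$ and $f_Q^\sharp$ be the corresponding right hand sides of \eqref{rep}. On $I$, we have $\Gamma=\Gamma^\flat+\Gamma^\sharp$, where
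$$
\Gamma^\sharp=\frac{K'}K\E\Big[\sum_Q\chi_Q^2f_Q^\sharp\,f'(u-m)\Big],\qquad
\Gamma^\flat=\frac{K'}K\sum_Q\chi_Q\Gamma_Q,\qquad\Gamma_Q=\E\big[f_Q^\flat\,\chi_Qf'(u-m)\big].
$$
Note that $\|\sum_Q\chi_Q^2f_Q^\sharp\|_{L^\infty(I;L^2)}\lesssim\|\Phi^\sharp\|$ and that $\|f'(u-m)\|_{L^2L^\infty}\lesssim1$. The Cauchy--Schwarz inequality in $t$, $\omega$ and $I$ therefore gives the acceptable bound
$$
\|\Gamma^\sharp\|_{L^1L^2}\lesssim\frac{K'}KK^{1/2}\alpha\ell^{1/2}\Big(\sum_I\tau\lambda_I^2\Big)^{1/2}\lesssim M^{-11/8}.
$$

\emph{Step 3. Velocity averaging.} By \eqref{rep}, the Fourier coefficient $\widehat\Gamma_Q(t,n)$ is the sum over the signs, and the integral over $t_1,t_2\le t$ against $d\nu\,d\nu$, of
\begin{equation}\label{osc}
\sum_{\xi+\eta=n}e^{i(t-t_1)\psi_\pm(\xi)+i(t-t_2)\psi_{\pm'}(\eta)}c(\xi,\eta),\qquad
c(\xi,\eta)=\E\big[\widehat\Phi{}^\flat_{Q,\pm}(t_1,\xi)\,\widehat\Phi{}'_{Q,\pm'}(t_2,\eta)\big].
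\end{equation}
Here $\Phi'$ stands for $\Phi'(u-m)$.

Fix $n$ with $|n|\sim N$. We claim that the number of $\xi\in\Z^3$ with $|\xi|\sim K$ for which $\psi_\pm(\xi)+\psi_{\pm'}(n-\xi)$ lies in a given interval of length $\tau^{-1}$ is $O(\mathcal N)$, where
$$
\mathcal N=\frac{K^3}{\tau\min(K,N)}.
$$
Since the phase is Lipschitz and $\tau^{-1}\ge1$, it is enough to bound the corresponding volume. The phase equals $l_Q\cdot n\pm r_1\pm'r_2$, where $r_1=|\xi|_Q$ and $r_2=|n-\xi|_Q$. After integration in the angle around $n$, the volume element in these bipolar coordinates is comparable to $r_1r_2N^{-1}dr_1dr_2$. We have $r_1\sim K$ and $r_2\lesssim\max(K,N)$. For each $r_1$, the variable $r_2$ is confined to an interval of length $O(\tau^{-1})$. The claim follows.

If every interval of length $\tau^{-1}$ contains $O(\mathcal N)$ of the real numbers $\varphi_\xi$, then
$$
\int_I\Big|\sum_\xi c_\xi e^{it\varphi_\xi}\Big|^2dt\lesssim\tau\mathcal N\sum_\xi|c_\xi|^2 ,
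$$
as one sees by inserting a smooth cutoff and using Schur's test. We apply this to \eqref{osc}, after the Cauchy--Schwarz inequality in $(t_1,t_2)$. We then apply \eqref{flat}, taking for $W$ each of the variables $\widehat\Phi{}'_{Q,\pm'}(t_2,\eta)$. We obtain
$$
\sum_Q\sum_{|n|\sim N}\int_I|\widehat\Gamma_Q(t,n)|^2dt\lesssim\tau\mathcal N\sum_{Q,\pm,\pm'}\iint\sum_{\xi,\eta}|c(\xi,\eta)|^2d\nu\,d\nu\lesssim\tau\mathcal N\beta^2\,\E\|\Phi'\|^2 .
$$
Only the frequencies $|n|\sim N$ of $\Gamma_Q$ contribute to $P_N\Gamma^\flat$, because $N\gg\tau^{-1}$. Using $\sum_Q\chi_Q^2\lesssim1$ and \eqref{high}, we get
$$
\|P_N\Gamma^\flat\|_{L^1(I;L^2)}\lesssim\frac MK\,\tau^{1/2}\frac{K^{3/2}}{\min(K,N)^{1/2}}\,\lambda_I^2K^{1/2}M^2\alpha^2\lesssim\tau^{1/2}\lambda_I^2M^4\alpha^2N^{-1/2}.
$$
The sum over $I$ is $O(M^{17/4}\alpha^2N^{-1/2})$. Since $M^{17/4}\alpha^2=M^{9/4-2\sigma-32\e}\le M^{-2/3-32\e}$, the proposition is proved.
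\end{proof}

\section{Almost sure local existence}\label{s.mean}
We first show that, at frequency $M$, the mean has the regularity required by the deterministic theory. Let $\kappa=7/6+3\e$.

\begin{proposition}\label{mean}
If $T$ is small, then for every $M\ge M_0$ and every $M$-cell of $\Omega_1$, we have $\|m_M\|_{S_M}\lesssim M^{-\kappa}$ on $[0,t_M]$.
\end{proposition}
\begin{proof}
Let $\Theta$ be the smallest constant such that
\begin{equation}\label{Theta}
\|\bmm_N\|_{L^\infty L^2}\le\Theta N^{-\kappa}\max(1,M/N)^{2/\e}
\end{equation}
for all $M\ge M_0$, all $M$-cells of $\Omega_1$ and all $N\le M$. It is finite, because the solutions are bounded in $\mathcal H^3$. Since $\E_M=\E_M\E_N$ for $N>M$, the bound \eqref{Theta} also holds for $N>M$. For $N\le16L$, it holds with $O(1)$ in place of $\Theta$, by \eqref{b1}. We therefore fix $N$ with $16L<N\le M$.

\emph{The data.} By (A1), (A2) and \eqref{close},
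$$
P_N\partial m(0)=P_N\big(G(m(0))\E_M\zeta\big)+O_{L^2}(N^{-\sigma}).
$$
Write $\zeta=\zeta^-+\zeta^+$ according to $\omega=(\omega^-,\omega^+)$. The part $\zeta^-$ is constant on the cell, is bounded in $L^2$, and has spectrum in $\{|n|\le L\}$. It meets only $G(m(0))_{>N/16}$, which is $O(N^{-\sigma})$ in $L^\infty$ by (A1). For the other part, Lemma~\ref{gauss}(ii) gives $|\E_M\omega^+|\le2\ell^{1/2}$, so that
$$
\|\E_M\zeta^+\|_{L^2}\lesssim L^{-1/2-s}\ell^{1/2}\le M^{1/2}\alpha\ell^{1/2}\le M^{-3/2}.
$$
Hence $\|\partial m_N(0)\|_{L^2}\lesssim N^{-\kappa}$.

\emph{The equation.} We average \eqref{QW} over the cell. By \eqref{b1} and \eqref{close},
$$
\partial_t^2m=\E_M[a(u)\partial\nabla u]+q(m)\,\E_M[\partial u\otimes\partial u]+O_{L^1L^2}(M^{-\sigma}).
$$
Apply $P_N$. By \eqref{b2}, the contribution of $q(m)_{>N/16}$ is $O(N^{-\sigma})$ in $L^1L^2$. The rest of $q(m)$ is bounded and meets only frequencies $\sim N$. It remains to study the two averages at frequencies $\sim N$. We expand them in terms of the form \eqref{Pi}.

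If $K'\le32M$, we replace $\E_M\Pi(u)$ by $\Pi(m)$. If $K'>32M$, we set $M'=K'/32$ and $m'=\E_{M'}u$, and we replace $\E_M\Pi(u)=\E_M\E_{M'}\Pi(u)$ by $\E_M\Pi(m')$. By Proposition~\ref{cov}, the total error in $L^1L^2$ is
$$
\lesssim\sum_{M'\ge M}(\log M')^2M'^{\,-2/3-10\e}N^{-1/2}\lesssim N^{-\kappa}.
$$

The terms with $K'>32M$ have $K\sim K'$. We bound $\bmm'_K$ in $L^2L^\infty$ by \eqref{b1}, and $\bmm'_{K'}$ in $L^\infty L^2$ by \eqref{Theta}. Their sum is $O(T^{1/2}\Theta M^{-\kappa})$ in $L^1L^2$.

The terms with $K'\le32M$ add up to $a(\tilde m)\partial\nabla\tilde m$ and $\partial\tilde m\otimes\partial\tilde m$, where $\tilde m=m_{\le32M}$. Splitting $a(m)$ as in \eqref{para}, we have at each time, for $N'\sim N$,
$$
\|P_N(a(\tilde m)\partial\nabla\tilde m)-a(m)\partial\nabla m_N\|_{L^2}+\|P_{N'}(\partial\tilde m\otimes\partial\tilde m)\|_{L^2}\lesssim\sum_K\|\bmm_K\|_{L^\infty}\sum_{K'\gtrsim N}\|\bmm_{K'}\|_{L^2}.
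$$
The right hand side is again estimated by \eqref{b1} and \eqref{Theta}. Lemma~\ref{strich} for the operator $\Box_m$ now gives
$$
\|m_N\|_{S_N}\lesssim N^{-\kappa}+T^{1/2}\Theta N^{-\kappa}(M/N)^{2/\e}.
$$
It follows that $\Theta\lesssim1+T^{1/2}\Theta$, and so $\Theta\lesssim1$ for $T$ small. Taking $N=M$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniform}]
Let $\omega\in\Omega_1$ and $M\ge M_0$. On $[0,t_M]$, we write $\bu_M=z+(e+\bmm_M)$ as in \eqref{fluct}. By \eqref{num}, \eqref{BK} and Bernstein's inequality,
$$
M^{\sigma-1}\|z\|_{L^\infty L^\infty}\lesssim M^{-15\e},\qquad M^{3/2}\|e\|_{L^\infty L^2}+\|e\|_{L^\infty L^\infty}\lesssim M^{-1/48}.
$$
By Proposition~\ref{mean},
$$
M^{\rho-1}\|\bmm_M\|_{L^\infty L^2}+M^\e\|\bmm_M\|_{L^2L^\infty}\lesssim M^{-\e}.
$$
The interval $[t_M,T_*]$ has length at most $M^{-10}$. On it, we take $Z=z(t_M)$ and use \eqref{b3}. Altogether, $|\bu_M|_M\lesssim M^{-\e}$ on $[0,T_*]$. We fix $M_0$ so large that $|\bu_M|_M\le1$ for all $M\ge M_0$, and that $\gamma(\Omega_0\setminus\Omega_1)\le\delta$.

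For $M<M_0$, we take $R=0$. Then \eqref{b3} gives $|\bu_M|_M\le C_0A+CM_0^4T$. We finally choose $T$ so small that this is at most $C_0A+1$. Thus $\|u\|_X<B$ on $[0,T_*]$, and $T_*=T$ by \eqref{stop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\e$ so that $\sigma>r$, and so that $\sigma>3/2$ if $s>3/2$. Let $\zeta=P_{\le J}(u_0,\nabla u_0,u_1)$ and $\Omega_0=\{\|\zeta\|_{C^{s-1-\e}}\le A'\}$. For $A'$ large, $\gamma(\Omega_0)\ge1-\delta$ for every $J$.

Let $\Psi(u)=(u,a(u))$ be the enlarged unknown of Section~\ref{s.class}. Its data are $\Psi(P_{\le J}u_0)$ and $\Psi'(P_{\le J}u_0)P_{\le J}u_1$. They satisfy (A1), and (A2) with zero remainder. Multiplication by a Lipschitz function is bounded on $H^{\pm1/2}$, and $P_{\le J}u_1$ is bounded in $L^\infty$. Hence the difference of two such data is $O(\|\zeta-\zeta'\|_{H^{-1/2}})$ in $\mathcal H^{1/2}$, which gives (A3). The constants do not depend on $J$. Proposition~\ref{uniform} therefore gives the uniform bounds, with probability at least $1-2\delta$.

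By Fatou's lemma, with probability at least $1-2\delta$ we have $\|u^J\|_X\le B$ on $[0,T]$ for infinitely many $J$. By \eqref{b1}, \eqref{b3} and the Arzel\`a--Ascoli theorem, a subsequence of these solutions converges uniformly, and the pairs $(u^J,\partial_tu^J)$ converge in $C([0,T];\mathcal H^r)$. Since $r>1$, the limit solves \eqref{QW}. By weak compactness it belongs to $X$, so it satisfies \eqref{class}. As $\delta$ is arbitrary, a solution exists almost surely. Uniqueness for $s>3/2$ follows from Remark~\ref{unique}.
\end{proof}

\section{The Einstein vacuum equations}\label{s.ein}
This section proves Theorem~\ref{einstein}. Let $\zeta=P_{\le J}\Sigma$ and
$$
\Omega_0=\{\|\zeta\|_{C^{s-1-\e}}\le A',\ \|\zeta\|_{L^2}\ge1/A'\}.
$$
For $A'$ large, $\gamma(\Omega_0)\ge1-\delta$ for all large $J$. For $\omega\in\Omega_0$, the Lichnerowicz equation with $\zeta$ in place of $\Sigma$ has a unique positive solution $\phi$, which is smooth \cite{Is}.

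\begin{lemma}\label{conf}
On $\Omega_0$, uniformly in $J$, we have
$$
\phi\sim1,\qquad\|\phi\|_{C^{s+1-\e}}\lesssim1,\qquad\|\phi-\phi'\|_{H^1}\lesssim\|\zeta-\zeta'\|_{H^{-11/24}}.
$$
\end{lemma}
\begin{proof}
At a maximum of $\phi$, we have $\frac23H^2\phi^{12}\le|\zeta|^2$, so $\phi\lesssim1$. Consequently $(-8\Delta+C)\phi\ge c|\zeta|^2$ for some $C,c>0$. The Green function of $-8\Delta+C$ is bounded below by a positive constant, so $\phi\gtrsim\|\zeta\|_{L^2}^2\gtrsim1$. The second bound follows from Schauder's estimates.

Next, we have
$$
(-8\Delta+V)(\phi-\phi')=\phi'^{\,-7}(\zeta+\zeta')\cdot(\zeta-\zeta'),
$$
where $V\gtrsim1$ because $\phi^5$ is increasing and $\phi^{-7}$ is decreasing. Since $s-1-\e>11/24$, multiplication by $\phi'^{\,-7}(\zeta+\zeta')$ is bounded on $H^{11/24}$. Testing the equation with $\phi-\phi'$ gives the last bound.
\end{proof}

Define $(h,k)$ by \eqref{lich}, with $\zeta$ in place of $\Sigma$. At $t=0$, set
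$$
g_{00}=-1,\qquad g_{0i}=0,\qquad g_{ij}=h_{ij},\qquad\partial_tg_{ij}=-2k_{ij}.
$$
The wave coordinate condition determines $\partial_tg_{0\mu}$ as a smooth function of $h$, $\nabla h$ and ${\rm tr}_hk=H$. After division by $g^{00}$, the reduced Einstein equations take the form \eqref{QW}, on the open set of metrics such that $g^{00}<0$ and $(g^{ij})>0$. By the theorem of Choquet-Bruhat \cite{CB}, their solution with these data is Ricci flat as long as it is smooth.

Let $u$ be the enlarged unknown. Then $u(0)$ is a smooth function of $\phi=g_{11}^{1/4}$, and
$$
\partial u(0)=G(u(0))\zeta+G_0(\phi,\nabla\phi),
$$
with $G$ and $G_0$ smooth. Lemma~\ref{conf} gives (A1) and (A2). For two points of $\Omega_0$, it gives
$$
\|w(0)\|_{H^1}+\|\partial w(0)-G(u(0))(\zeta-\zeta')\|_{L^2}\lesssim\|\phi-\phi'\|_{H^1}\lesssim\|\zeta-\zeta'\|_{H^{-11/24}}.
$$
Since $G(u(0))$ is a Lipschitz function, it multiplies $H^{-1/2}$, and (A3) follows. The family is therefore admissible, uniformly in $J$.

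Proposition~\ref{uniform} now gives the uniform bounds. The compactness argument in the proof of Theorem~\ref{main} gives a subsequence converging to a Lorentzian metric $g$ in the class \eqref{class}. By Lemma~\ref{conf}, the conformal factors converge in $C^2$ along this subsequence to a positive solution of \eqref{lich}, which is unique by the maximum principle. Thus $g$ induces the required data. Finally, the metrics converge uniformly and their Christoffel symbols converge in $C([0,T];L^2)$. The Ricci tensors therefore converge as distributions, and ${\rm Ric}(g)=0$. \qed

\appendix
\section{Almost Lipschitz functions of Gaussian variables}
We use four classical facts.
\begin{itemize}
\item (Kirszbraun) A Lipschitz map from a subset of $\R^D$ to a Hilbert space extends to $\R^D$ with the same constant.
\item (Concentration, see \cite{Le}) A real $\beta$-Lipschitz function deviates from its mean, or from its median, by more than $\beta y$ on a set of $\gamma$-measure at most $2e^{-y^2/2}$.
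\item (Poincar\'e, see \cite{Le}) The variance of such a function is at most $\beta^2$.
\item (Talagrand \cite{Tal}) If the law of $\omega$ has relative entropy $S$ with respect to $\gamma$, then $\omega$ can be coupled with a standard Gaussian vector $\tilde\omega$ so that $\E|\omega-\tilde\omega|^2\le2S$.
\end{itemize}

\begin{lemma}\label{gauss}
Let $\ell\ge1$, let $E\subset\R^D$ be a Borel set, and let $\Phi$ be a Borel map from $E$ to a separable Hilbert space such that
$$
\|\Phi(\omega)-\Phi(\omega')\|\le\beta\big(|\omega-\omega'|+\ell^{1/2}\big).
$$
The following hold with constants independent of $D$.

{\rm(i)} Suppose that the target is the space of trigonometric polynomials on $\T^3$ of degree at most $2K$, with the $L^2$ norm. Then there is a polynomial $\Phi_0$ such that, for $\omega\in E$ outside a set of measure at most $e^{-4\ell}$,
$$
\Phi(\omega)-\Phi_0=z+e,\qquad\|z\|_{L^\infty}\lesssim\beta K^{3/2}(\log2K)^{1/2},\qquad\|e\|_{L^2}\lesssim\beta\ell^{1/2}.
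$$

{\rm(ii)} Suppose that $\gamma(E)\ge e^{-2\ell}$, and let $\omega$ have the law $\gamma(\,\cdot\mid E)$. Then $|\E\omega|\le2\ell^{1/2}$. Moreover, on an enlarged probability space, $\Phi(\omega)-\E\Phi(\omega)=\Phi^\flat+\Phi^\sharp$, where
\begin{equation}\label{flat}
\E\|\Phi^\sharp\|^2\lesssim\beta^2\ell,\qquad\|\E[W\Phi^\flat]\|^2\lesssim\beta^2\,\E|W|^2
\end{equation}
for every square integrable scalar random variable $W$.
\end{lemma}
\begin{proof}
On a maximal $\ell^{1/2}$-separated subset of $E$, the map $\Phi$ is $2\beta$-Lipschitz. Let $\tilde\Phi$ be a $2\beta$-Lipschitz extension of this restriction to $\R^D$. By maximality, $\|\Phi-\tilde\Phi\|\le4\beta\ell^{1/2}$ on $E$. Let $\Phi_0=\int\tilde\Phi\,d\gamma$.

(i) The value of $\tilde\Phi-\Phi_0$ at a point of $\T^3$ is a centered function of $\omega$, with Lipschitz constant $O(\beta K^{3/2})$. The supremum of a polynomial of degree $2K$ is controlled by its values at $O(K^3)$ points. By concentration, with probability more than $1/2$, the polynomial $\tilde\Phi-\Phi_0$ lies in the ball of $L^\infty$ of radius $C\beta K^{3/2}(\log2K)^{1/2}$. Its $L^2$ distance to this ball is a $2\beta$-Lipschitz function of $\omega$, with median zero. A second use of concentration proves (i).

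(ii) The relative entropy of the law of $\omega$ is $-\log\gamma(E)\le2\ell$. Take a coupling with $\E|\omega-\tilde\omega|^2\le4\ell$; this gives the bound on $\E\omega$. Set $\Phi^\flat=\tilde\Phi(\tilde\omega)-\Phi_0$. Then $\Phi^\sharp$ is $\Phi(\omega)-\tilde\Phi(\tilde\omega)$ minus its mean, which gives the first bound in \eqref{flat}. By the Poincar\'e inequality, $\E|\langle\Phi^\flat,y\rangle|^2\lesssim\beta^2\|y\|^2$ for every vector $y$. The second bound follows by the Cauchy--Schwarz inequality and duality.
\end{proof}

\end{document}
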